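\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}[pro]{Lemma}
\newtheorem{theorem}[pro]{Theorem}
\newtheorem{corollary}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[pro]{Definition}
\newtheorem{remark}[pro]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[A Lefschetz theorem in quaternionic K\"ahler geometry]
{Mixed volumes and a Lefschetz theorem on negative quaternionic K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the topology of a complete quaternionic K\"ahler manifold of negative
scalar curvature, bounded geometry and dimension $4n\geq 12$. We prove that
two-dimensional complexes can be deformed off any compact set of small relative
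volume. Consequently a quaternionic contact manifold has the same fundamental
group as any of its quaternionic K\"ahler fillings, and the fundamental group of
a closed negative quaternionic K\"ahler manifold is finite or simply connected
at infinity. Neither local symmetry nor a sign of the sectional curvature is
assumed. The proof rests on a quaternionic analogue of the Alexandrov--Fenchel
inequality.
\end{abstract}
\maketitle

\section*{Introduction}
Conformal structures and $CR$ structures occur at infinity of real and complex
hyperbolic manifolds. In both geometries the boundary may have a different
fundamental group from the interior. A cocompact lattice of ${\rm SO}(n-1,1)$
acting on $\HH^n_{\RR}$ gives a disconnected boundary. A cocompact lattice of
${\rm SU}(n-1,1)$ acting on $\HH^n_{\mathbb C}$ gives a disc bundle, whose
boundary circles die in the interior. The third geometry of this series is that
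of quaternionic K\"ahler manifolds of negative scalar curvature. They are the
leaf spaces of the quaternionic $CR$ manifolds of type $(3,4n)$ of Alekseevsky
and Kamishima \cite{AK}, and their boundaries at infinity carry
pseudo-conformal quaternionic (quaternionic contact) structures. (See
\cite{Bi}.) Complete examples exist in infinite dimensional families
\cite{Le}, while it is not known whether every closed example is locally
symmetric (cf.\ \cite[Question 14.1]{Ye}).

This raises the problem of which global restrictions the holonomy
${\rm Sp}(n)\cdot{\rm Sp}(1)$ imposes by itself. In degree one, Corlette
\cite{Co} proved that a quaternionic hyperbolic manifold has at most one end of
infinite volume; for general metrics compare \cite{Le}, \cite{KLZ}.
Weitzenb\"ock formulas also give vanishing theorems for real cohomology
\cite{SW}. We shall treat degree two at the level of homotopy, where the
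question is nonlinear.

Throughout, $(X,g)$ is a connected complete quaternionic K\"ahler manifold of
dimension $4n\geq 12$ with ${\rm Ric}=-4(n+2)g$. We assume that it has
\emph{bounded geometry}: for some $b$, the curvature is bounded by $b$ and the
injectivity radius is at least $1/b$. For a compact set $B$, let $B_r$ be its
closed $r$-neighborhood and put $v(B)=\vol B_1$. The main result is proved in
\S\ref{deform}.

\medskip\noindent{\bf Theorem A.}
{\em There are $\varepsilon,K>0$, depending only on $n$ and $b$, with the
following property. Let $B\subset X$ be compact with
$v(B)\leq\varepsilon\vol X$ $($no condition if $X$ is noncompact$)$. Then there
is a compact set $C\supset B$ with $\vol C\leq Kv(B)$ such that every map
$(L,L_0)\to(X,X\setminus C)$ of a finite simplicial pair of dimension at most
$2$ is homotopic, relative to $L_0$, to a map into $X\setminus B$.}

\medskip
In \S\ref{top} we deduce a Lefschetz theorem. It applies in particular to every
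quaternionic K\"ahler metric which is asymptotically quaternionic hyperbolic in
the sense of \cite{Bi}, with its quaternionic contact boundary $M$.

\medskip\noindent{\bf Theorem B.}
{\em If $X$ is the interior of a compact manifold $\bar X$ with nonempty
boundary $M$, then $(\bar X,M)$ is $2$-connected. Thus $M$ is connected,
$\pi_1(M)\to\pi_1(\bar X)$ is an isomorphism and $\pi_2(M)\to\pi_2(\bar X)$ is
surjective.}

\medskip
For closed manifolds we obtain a restriction on the fundamental group.

\medskip\noindent{\bf Theorem C.}
{\em If $X$ is closed, then $\pi_1(X)$ is either finite, or one-ended and simply
connected at infinity. If $X$ is also aspherical, then its universal covering
is diffeomorphic to $\RR^{4n}$.}

\medskip
The tool is the operator $Du=ug+\frac12\nabla^2u$. Although the scalar
curvature is negative, its quaternionic part behaves like the operator
$ug+\nabla^2u$ on the round sphere, which governs support functions of convex
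bodies. In \S\ref{hess} and \S\ref{mixed} we use it to define a symmetric
\emph{mixed volume} $V$ of four functions and a class of \emph{admissible}
functions, and we prove:

\medskip\noindent{\bf Theorem D.}
{\em Let $\f,\psi$ be admissible and let $w\in C^{1,1}(X)$ have compact support.
\begin{itemize}
\item[(i)] If $X$ is closed, then
$V(w,w,\f,\psi)\,V(\f,\f,\f,\psi)\leq V(w,\f,\f,\psi)^2$.
\item[(ii)] If $X$ is noncompact, then $V(w,w,\f,\psi)\leq0$.
\end{itemize}}

\medskip
For $\f=\psi=1$ this is the spectral gap $8n$, which goes back to \cite{Co} in
the hyperbolic case. The general case forces exponential decay of an energy
along a nonlinear flow (\S\ref{flow}). The superlevel sets of that flow gain
only cells of dimension at least three, and Theorem A follows.

The closest earlier results known to us concern other classes of spaces.
Fr\k{a}czyk and Lowe \cite{FL} proved codimension two expansion for octonionic
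hyperbolic manifolds, using minimal submanifolds and decay of matrix
coefficients. Bader and Sauer \cite{BS} proved waist inequalities in
codimension two for finite coverings of a manifold with Kazhdan fundamental
group. The operator $D$ is a form of the Baston operator \cite{Ba}, whose
Monge--Amp\`ere theory on quaternionic manifolds is due to Alesker \cite{Al}.
Our proof of Theorem D follows the Bochner method of Shenfeld and van Handel
\cite{SvH} for convex bodies.

Theorem A is false for complexes of dimension $4$, and it is false without the
bound on the injectivity radius (Remark \ref{sharp}). We do not settle the case
of complexes of dimension $3$, nor the case $\dim X=8$.

\section{Quaternionic Hessian}\label{hess}
The letter $c$ denotes positive constants which depend only on $n$ and $b$, and
which may change from one occurrence to the next.

\subsection{A cubic form}
Let $J_1,J_2,J_3$ be a local basis of the quaternionic structure. For a
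symmetric $2$-tensor $A$ put
\[
A^{\HH}=\tfrac14\Bigl(A+\sum_\alpha A(J_\alpha\,\cdot,J_\alpha\,\cdot)\Bigr).
\]
Its eigenvalues are $\mu_1,\dots,\mu_n$, each repeated four times. Let $\sigma$
be the symmetric trilinear form determined by
\[
\sigma(A,A,A)=\binom n3^{-1}\sum_{i<j<k}\mu_i\mu_j\mu_k .
\]
It is parallel, it depends only on the $\HH$-parts of its arguments, and
$\sigma(A,g,g)=\tr A/4n$.

For a covector $\xi$, the form $(\xi^2)^{\HH}$ is supported on one quaternionic
line. By interlacing, all but one of the $\mu_i(A+t\xi^2)$ stay bounded as
$t\to\infty$. Hence the cubic has degree at most one in $t$, which gives the
first of the identities
\begin{equation}\label{rank}
\sigma(\xi^2,\xi^2,A)=0,\qquad \sigma(\xi^2,\xi\odot\eta,A)=0.
\end{equation}
The second follows by differentiating in $\xi$. Here $\odot$ is the symmetric
product.

The polynomial $\prod\mu_i$ is hyperbolic with respect to $g$. Our cubic is a
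positive multiple of its $(n-3)$-rd derivative in the direction $g$, so it is
hyperbolic too. Let $\Gamma$ be the component of $\{\sigma(A,A,A)>0\}$
containing $g$. By G\aa rding's theory \cite{Ga}, $\Gamma$ is an open convex
cone containing the positive definite forms, $\sigma>0$ on
$\Gamma\times\Gamma\times\Gamma$, and
\begin{equation}\label{garding}
\sigma(Z,A,A')^2\geq\sigma(Z,Z,A')\,\sigma(A,A,A')
\qquad(A,A'\in\Gamma,\ Z\text{ arbitrary}).
\end{equation}
Put $F(A)=\sup\{\lambda\mid A-\lambda g\in\Gamma\}$. This function is concave,
positively homogeneous and monotone. It satisfies $F(A+\lambda g)=F(A)+\lambda$
and $F(A)\leq\tr A/4n$. Therefore
\begin{equation}\label{bellman}
F(A)=\min_{S\in\mathcal S}\tr(SA),
\end{equation}
where $\mathcal S$ is a compact set of positive semidefinite forms of trace
one, invariant under parallel transport.

\begin{lemma}\label{cone}
{\rm (1)} Each $A\in\Gamma$ has at least three positive eigenvalues.

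{\rm (2)} If $A\in\bar\Gamma$, then $\sigma(A,A,A)\leq3F(A)\,\sigma(A,A,g)$.
\end{lemma}
\begin{proof}
(1) Otherwise $A\leq\xi^2+\eta^2$ for some $\xi,\eta$, so that
$\xi^2+\eta^2\in\Gamma$. But the cubic vanishes there by \eqref{rank}.

(2) The cubic vanishes at $A-F(A)g$, so
\[
\sigma(A,A,A)=3\int_0^{F(A)}\sigma(A-\lambda g,A-\lambda g,g)\,d\lambda .
\]
The integrand is at most $\sigma(A,A,g)$, since $\sigma\geq0$ on
$\bar\Gamma\times\bar\Gamma\times\bar\Gamma$.
\end{proof}

\subsection{The operator $D$}
Put $Du=ug+\frac12\nabla^2u$, so that $D1=g$. Define the symmetric tensor
$T(A,A')$ by $\langle T(A,A'),Z\rangle=\sigma(Z,A,A')$. If $A,A'\in\Gamma$, it
is positive definite. Indeed $A-\lambda g,A'-\lambda g\in\Gamma$ for some
$\lambda>0$, whence $\sigma(\xi^2,A,A')\geq\lambda^2|\xi|^2/4n$.

The next lemma is a metric form of the multiplicative property of the Baston
complex. (Compare \cite{Al}.)

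\begin{lemma}\label{div}
For smooth functions $u,u'$, the tensor $T(Du,Du')$ is divergence free.
\end{lemma}
\begin{proof}
Fix a point and put $N(Y_1;Y_2,Y_3)=(\nabla_{Y_1}\nabla^2u)(Y_2,Y_3)$. It is
symmetric in the last two variables, and
\begin{equation}\label{ricci}
N(Y_1;Y_2,Y_3)-N(Y_2;Y_1,Y_3)=R(Y_1,Y_2,\nabla u,Y_3).
\end{equation}
Recall Alekseevsky's decomposition $R=R_0+W$ (see \cite{Sa}). Here $R_0$ is the
curvature tensor of $\HH^n_{\HH}$ with sectional curvature in $[-4,-1]$. On
$TX\otimes\mathbb C=E\otimes H$,
\[
W(e_1h_1,\dots,e_4h_4)=W_0(e_1,\dots,e_4)\,\omega(h_1,h_2)\,\omega(h_3,h_4),
\]
with $W_0$ symmetric and $\omega$ the symplectic form of $H$. We solve
\eqref{ricci} separately for $R_0$ and for $W$.

Let $\beta$ be a Busemann function on $\HH^n_{\HH}$. Its Hessian has eigenvalue
$0$ on $\nabla\beta$, eigenvalue $2$ on the $J_\alpha\nabla\beta$, and
eigenvalue $1$ on the complement. So every multiple $f$ of $e^{-2\beta}$
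satisfies $(\nabla^2f)^{\HH}=-2fg$. Identify our tangent space with one of
$\HH^n_{\HH}$ and choose $f$ with $df=du$ there. Then $N_0=\nabla\nabla^2f$
solves \eqref{ricci} for $R_0$, and $N_0(Y;\cdot,\cdot)^{\HH}=-2\,du(Y)g$.

By the Bianchi identity,
\[
N_1(Y_1;Y_2,Y_3)=\tfrac13\bigl(W(Y_1,Y_2,\nabla u,Y_3)+W(Y_1,Y_3,\nabla u,Y_2)\bigr)
\]
solves \eqref{ricci} for $W$. Averaging $W$ over ${\rm Sp}(1)$ in its second
and fourth variables gives a multiple of $\omega(h_2,h_4)$, hence a form which
is skew in those variables. Thus $N_1(Y;\cdot,\cdot)^{\HH}=0$.

It follows that $P=\frac12(N-N_0-N_1)$ is totally symmetric and that
$(\nabla_YDu)^{\HH}=P(Y;\cdot,\cdot)^{\HH}$. Write $P$ as a linear combination
of cubes $\xi^3$. For an orthonormal frame $\{Y_i\}$, the sum
$\sum_i\sigma(Y_i\odot\eta,\nabla_{Y_i}Du,Du')$ is then a combination of terms
$\sigma(\xi\odot\eta,\xi^2,Du')$, which vanish by \eqref{rank}. The same holds
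with $u$ and $u'$ exchanged. The two sums add up to $(\dv T(Du,Du'))(\eta)$.
\end{proof}

\begin{remark}\label{smooth}
We shall use the following smoothing. Let $u$ be a Lipschitz function on $X$,
or on $X\times I$ for an interval $I$, with bounded Hessian in the $X$
variables. Suppose that $u$ is smooth outside a compact subset of $X$.
Convolution in charts and a partition of unity on $X$ give smooth $u_j$, equal
to $u$ outside a compact subset of $X$, such that $u_j\to u$ and
$\nabla u_j\to\nabla u$ uniformly, and $\nabla^2u_j\to\nabla^2u$ boundedly
almost everywhere. (We shrink $I$ slightly.)

Suppose that $F(\nabla^2u)\geq\lambda u+\lambda'\partial_tu$ almost everywhere,
with constants $\lambda,\lambda'$. By \eqref{bellman} this is a family of
linear inequalities with equicontinuous coefficients. Hence $u_j$ satisfies it
up to an error tending uniformly to zero.
\end{remark}

\section{Mixed volume}\label{mixed}
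For $C^{1,1}$ functions $u_0,\dots,u_3$, one of which has compact support, put
\[
V(u_0,u_1,u_2,u_3)=\int_Xu_0\,\sigma(Du_1,Du_2,Du_3).
\]
For smooth functions, Lemma \ref{div} shows that this equals
\[
\int_X u_0u_1\,\sigma(g,Du_2,Du_3)-\tfrac12\int_XT(Du_2,Du_3)(\nabla u_0,\nabla u_1).
\]
So $V$ is symmetric in its four variables. By Remark \ref{smooth} the same is
true for $C^{1,1}$ functions.

\begin{definition}
A positive $C^{1,1}$ function $\f$ is \emph{admissible} if $D\f\in\bar\Gamma$
almost everywhere and $\f-1$ has compact support.
\end{definition}

\begin{proof}[Proof of Theorem D]
By Remark \ref{smooth}, followed by the substitution
$\f\mapsto(\f+\lambda)/(1+\lambda)$ with small $\lambda>0$ (and likewise for
$\psi$), we may assume that $w,\f,\psi$ are smooth and $D\f,D\psi\in\Gamma$.
Put
\[
m=\f\,\sigma(D\f,D\f,D\psi)>0,\qquad
\mathcal Lu=-\frac1{2m}\dv\bigl(\f^2\,T(D\f,D\psi)\nabla u\bigr),
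\]
and use the inner product of $L^2(m\,d{\vol})$. Since
$D(\f u)=uD\f+d\f\odot du+\frac12\f\nabla^2u$, Lemma \ref{div} gives
\[
\f\,\sigma(D(\f u),D\f,D\psi)=m\,(1-\mathcal L)u .
\]
For $w=\f u$ we obtain $V(w,w,\f,\psi)=\langle(1-\mathcal L)u,u\rangle$. By
\eqref{garding} and the symmetry of $V$,
\[
\|(1-\mathcal L)u\|^2=\int\f\,\frac{\sigma(Dw,D\f,D\psi)^2}{\sigma(D\f,D\f,D\psi)}
\geq\int\f\,\sigma(Dw,Dw,D\psi)=\langle(1-\mathcal L)u,u\rangle .
\]
The operator $\mathcal L$ is elliptic and nonnegative, and it equals
$-\Delta/8n$ outside a compact set, where $\Delta=\tr\nabla^2$. It is therefore
a weighted Laplacian of a complete metric, and is essentially self-adjoint on
$C_c^\infty(X)$. The last inequality shows that its spectrum lies in
$\{0\}\cup[1,\infty)$. Its kernel consists of constants.

If $X$ is noncompact, its volume is infinite. Then the kernel is zero and
$1-\mathcal L\leq0$, which is (ii). If $X$ is closed, then
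$\langle(1-\mathcal L)u,u\rangle\leq\langle u,1\rangle^2/\langle1,1\rangle$,
which is (i).
\end{proof}

Let $\f\leq1$ be admissible and put $w=1-\f$. For $0\leq j\leq3$, let
$\sigma_j$ be the value of $\sigma$ on $j$ copies of $D\f$ and $3-j$ copies of
$g$. Define
\[
e_j=\int w\,\sigma_j\geq0,\qquad \mathcal E(\f)=\int(1-\f\,\sigma_3).
\]
If $\f'$ is also admissible, telescoping and the symmetry of $V$ give
\begin{equation}\label{tele}
\mathcal E(\f)-\mathcal E(\f')=\sum_{j=0}^3
V(\f'-\f,\underbrace{\f,\dots,\f}_{j},\underbrace{\f',\dots,\f'}_{3-j}).
\end{equation}
Taking $\f'=1$, we see that $\mathcal E=e_0+e_1+e_2+e_3$. Since $e_0=\int w$
and $e_1=\int w\f+\frac1{8n}\int|\nabla w|^2$,
\begin{equation}\label{dirichlet}
\int\bigl(w^2+|\nabla w|^2\bigr)\leq8n\,\mathcal E(\f).
\end{equation}

\begin{corollary}\label{chain}
If $\mathcal E(\f)\leq\frac12\vol X$, then $e_j\leq2e_{j+1}$ for $j=0,1,2$. In
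particular $\mathcal E(\f)\leq15e_3$.
\end{corollary}
\begin{proof}
We have
\[
e_0-e_1=V(w,w,1,1),\quad e_1-e_2=V(w,w,\f,1),\quad e_2-e_3=V(w,w,\f,\f).
\]
If $X$ is noncompact, these are nonpositive by Theorem D. If $X$ is closed,
then $V(\f,\f,\f,1)$ and $V(\f,\f,\f,\f)$ are at least
$\vol X-\mathcal E\geq\mathcal E$. So Theorem D bounds the three differences by
$e_0/2$, $e_2$ and $e_3$ respectively.
\end{proof}

\section{A flow of admissible functions}\label{flow}
Fix a nonempty compact set $B$ and write $v=v(B)$. Bounded geometry gives
$\vol B_r\leq ce^{cr}v$. Let $\tau\geq3$ be a parameter and put $a=e^{-\tau}$.
Smoothing functions of the distance to $B$, we obtain smooth functions
$0\leq\chi\leq1$ and $0\leq q\leq\tau$ with
\begin{align*}
&\chi=1\text{ on }B, &&\chi=0\text{ off }B_1, &&|\nabla\chi|,|\nabla^2\chi|\leq c,\\
&q=\tau\text{ on }B_1, &&\Sigma:=\operatorname{supp}q\subset B_{c\tau},
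&&|\nabla q|,|\nabla^2q|\leq1 .
\end{align*}
The function $\f_0=e^{-q}$ satisfies $D\f_0\geq\frac12\f_0g$, so it is
admissible. For a constant $c_0=c_0(n,b)$, which we now fix,
\begin{equation}\label{initial}
\mathcal E(\f_0)\leq c\vol\Sigma\leq e^{c_0\tau}v .
\end{equation}
Put $t_1=90c_0\tau$ and $t_2=t_1+\tau-2$. Define the obstacle
\[
h_t=1-(1-a)\chi\quad(0\leq t\leq t_1),\qquad h_t=1\quad(t_1<t\leq t_2).
\]
Then $\f_0\leq h_t$. We let $\f_0$ increase with speed $F(D\f)$ below this
obstacle, so that it is held at the value $a$ on $B$ until time $t_1$ and is
then released.

\subsection{Existence}
\begin{pro}\label{exist}
There is a Lipschitz function $\f$ on $X\times[0,t_2]$, nondecreasing in $t$
and with initial value $\f_0$, such that:
\begin{itemize}
\item[(1)] $\f_t=\f(\cdot,t)$ is admissible and $\f_0\leq\f_t\leq h_t$;
\item[(2)] $|\nabla\f_t|+|\nabla^2\f_t|\leq ce^{ct}$;
\item[(3)] almost everywhere $\partial_t\f\leq F(D\f)$, with equality where
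$\f_t<h_t$.
\end{itemize}
\end{pro}
\begin{proof}
We use a monotone scheme \cite{BaS} and a semiconcavity estimate of the kind
familiar for Bellman equations (cf.\ \cite{IL}). For small $\delta>0$ put
\[
\mathcal Mu(x)=(1+\delta)\min_{S\in\mathcal S}\ \operatorname*{avg}_{|\xi|=1}\
u\bigl(\exp_x(\sqrt{4n\delta}\,S^{1/2}\xi)\bigr).
\]
The operator $\mathcal M$ preserves order. For smooth $u$, Taylor's formula and
\eqref{bellman} give
\begin{equation}\label{consistent}
\mathcal Mu=u+\delta F(Du)+o(\delta)
\end{equation}
locally uniformly. In particular $\mathcal M\f_0\geq\f_0$ for small $\delta$.
Set $u_0=\f_0$ and $u_{j+1}=\min(h_{j\delta},\mathcal Mu_j)$. By induction,
\begin{equation}\label{monotone}
\f_0\leq u_j\leq u_{j+1}\leq\mathcal Mu_j,\qquad u_j\leq 1 .
\end{equation}
In particular $u_j=1$ off $\Sigma$.

For a smooth curve $\gamma$ put
$\Theta_\gamma=|\gamma'|^4+|\nabla_{\gamma'}\gamma'|^2$. Call a continuous
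function $u$ \emph{$\Lambda$-regular} if
$(u\circ\gamma)''\leq\Lambda\Theta_\gamma^{1/2}$ in the sense of distributions
for every $\gamma$. This property is preserved by minima. The functions $\f_0$
and $h_t$ are $c$-regular.

Let $\eta$ be a short parallel field along $\gamma$, and put
$\gamma_\eta=\exp_\gamma\eta$. Transported back to $\gamma$, the velocity and
the acceleration of $\gamma_\eta$ have the form
\[
A(\eta)\gamma',\qquad A(\eta)\nabla_{\gamma'}\gamma'+Q(\eta)(\gamma',\gamma').
\]
Here $A(0)={\rm id}$ and $Q(0)=0$. The first two derivatives of $A$ and $Q$ in
$\eta$ are bounded by $c$, since an Einstein metric of bounded geometry has
bounded derivatives of curvature. Hence
\[
\Theta_{\gamma_\eta}\leq(1+c|\eta|^2)\,\Theta_\gamma+(\text{a term linear in }\eta).
\]
Take $\eta=\sqrt{4n\delta}\,S^{1/2}\xi$ with $S$ and $\xi$ parallel along
$\gamma$. The linear term has average zero in $\xi$. By concavity of the square
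root, $\mathcal Mu$ is $(1+c\delta)\Lambda$-regular whenever $u$ is
$\Lambda$-regular. Thus $u_j$ is $\Lambda_j$-regular with
$\Lambda_j=ce^{cj\delta}$.

Taking geodesics for $\gamma$, we see that $u_j$ is semiconcave with constant
$\Lambda_j$. As $0\leq u_j\leq1$, it is $(1+\Lambda_j)$-Lipschitz. Moreover
\[
0\leq u_{j+1}-u_j\leq\mathcal Mu_j-u_j\leq c(1+\Lambda_j)\delta .
\]
Along a sequence $\delta\to0$, the functions $u_{\lfloor t/\delta\rfloor}$
therefore converge uniformly to a Lipschitz function $\f$, with
$\nabla^2\f_t\leq ce^{ct}g$ and $\f_0\leq\f_t\leq h_t$.

Apply \eqref{consistent} to test functions, as in \cite{BaS}. The inequalities
$u_j\leq\mathcal Mu_j$ and $u_{j+1}\leq\mathcal Mu_j$, and the equality
$u_{j+1}=\mathcal Mu_j$ below the obstacle, give respectively
\[
F(D\f_t)\geq0,\qquad \partial_t\f\leq F(D\f),\qquad
\partial_t\f\geq F(D\f)\ \text{ on }\{\f_t<h_t,\ t\neq t_1\}
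\]
in the viscosity sense. The first implies $\Delta\f_t\geq-8n$, also in the
sense of distributions. Together with semiconcavity this proves (2).

A Lipschitz function with bounded spatial Hessian has a parabolic second order
expansion almost everywhere (see \cite{CKS}). So the viscosity inequalities
hold almost everywhere, which proves (1) and (3).
\end{proof}

\subsection{Decay of the energy}
\begin{pro}\label{decay}
If $e^{c_0\tau}v\leq\frac12\vol X$, then $w=1-\f_{t_2}$ satisfies
\[
\int\bigl(w^2+|\nabla w|^2\bigr)\leq ce^{-\tau/90}v,\qquad |\nabla w|\leq e^{c\tau}.
\]
\end{pro}
\begin{proof}
Put $\mathcal E(t)=\mathcal E(\f_t)$. For $s<t$, apply \eqref{tele} to $\f_s$
and $\f_t$. All four terms are nonnegative. So $\mathcal E$ is Lipschitz and
nonincreasing, and Corollary \ref{chain} applies at all times by
\eqref{initial}. Keeping only the term $V(\f_t-\f_s,\f_t,\f_t,\f_t)$ and
letting $s\uparrow t$, we obtain for almost every $t$
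\[
-\mathcal E'\geq\int\partial_t\f\cdot\sigma_3 .
\]

We estimate $e_3=\int(1-\f_t)\sigma_3$. On the contact set $\{\f_t=h_t\}$ we
have $D\f_t=Dh_t$ almost everywhere. This set thus contributes at most $cv$
when $t\leq t_1$, and nothing when $t>t_1$. Off the contact set,
$\sigma_3\leq3\,\partial_t\f\cdot\sigma_2$ by Lemma \ref{cone}. By the
Cauchy--Schwarz inequality and Corollary \ref{chain}, the remaining
contribution is at most
\[
\Bigl(3\int(1-\f_t)^2\sigma_2\Bigr)^{1/2}\Bigl(\int\partial_t\f\cdot\sigma_3\Bigr)^{1/2}
\leq(6e_3|\mathcal E'|)^{1/2}\leq\tfrac12e_3+3|\mathcal E'| .
\]
Since $\mathcal E\leq15e_3$, it follows that
\[
\mathcal E\leq cv-90\,\mathcal E'\quad(t<t_1),\qquad
\mathcal E\leq-90\,\mathcal E'\quad(t>t_1).
\]
By \eqref{initial} and the choice of $t_1$, the first inequality gives
$\mathcal E(t_1)\leq cv$. The second then gives
$\mathcal E(t_2)\leq ce^{-\tau/90}v$. Now use \eqref{dirichlet} and Proposition
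\ref{exist}(2).
\end{proof}

\section{Deformation of two-dimensional complexes}\label{deform}
In this section $(L,L_0)$ is a finite simplicial pair of dimension at most $2$.
We say that a map $f:(L,L_0)\to(X,X\setminus B)$ \emph{can be pushed off $B$}
if it is homotopic relative to $L_0$ to a map into $X\setminus B$. By the
homotopy extension property, it suffices to find a homotopy into $X\setminus B$
during which $L_0$ stays in $X\setminus B$.

\begin{lemma}\label{morse}
A map $f:L\to\{\f_{t_2}>\frac12\}$ with $f(L_0)\cap\Sigma=\emptyset$ can be
pushed off $B$.
\end{lemma}
\begin{proof}
On $X\times[t_1,t_2]$ put $\psi=e^{t_1-t}\f$. Since
$F(D\f)=\f+\frac12F(\nabla^2\f)$, Proposition \ref{exist} gives
$\partial_t\psi\leq\frac12F(\nabla^2\psi)$. We have $\psi=a$ on
$B\times\{t_1\}$. As $e^{t_1-t_2}=e^2a$, we also have
$\psi\geq\frac12e^2a>3a$ on $f(L)\times\{t_2\}$ and on
$(X\setminus\Sigma)\times[t_1,t_2]$.

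Smooth $\psi$ by Remark \ref{smooth} and subtract a small multiple of $t$. On a
slightly smaller interval $I=[s_1,s_2]$ we get a smooth function $\theta$ with
\begin{equation}\label{strict}
\partial_t\theta<\tfrac12F(\nabla^2\theta),
\end{equation}
such that $\theta<2a$ on $B\times\{s_1\}$, while $\theta>3a$ on
$f(L)\times\{s_2\}$ and on $(X\setminus\Sigma)\times I$. Choose a regular value
$\lambda\in(2a,3a)$ and put
\[
U=\{\theta\geq\lambda\}\subset X\times I,\qquad U_s=U\cap\{t\leq s\}.
\]
After a small perturbation of $\theta$, the function $t$ is a Morse function on
the compact hypersurface $\{\theta=\lambda\}$, with no critical point at the
times $s_1,s_2$.

We apply Morse theory on manifolds with boundary to $t|U$ (cf.\ \cite{GM}).
There are no interior critical points. At a boundary critical point,
$\nabla\theta=0$ and $\partial_t\theta\neq0$, and the Hessian of $t$ on the
boundary is $-\nabla^2\theta/\partial_t\theta$. If $\partial_t\theta<0$, the
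homotopy type of $U_s$ does not change. If $\partial_t\theta>0$, one cell is
attached, whose dimension is the number of positive eigenvalues of
$\nabla^2\theta$. In that case $\nabla^2\theta\in\Gamma$ by \eqref{strict}, so
the dimension is at least $3$ by Lemma \ref{cone}. Hence $(U,U_{s_1})$ is
$2$-connected.

Let $L'=(L\times\{s_2\})\cup(L_0\times I)$. The pair $(L',L_0\times\{s_1\})$ is
homotopy equivalent to $(L,L_0)$, and $f\times{\rm id}$ maps it into
$(U,U_{s_1})$. This map can therefore be deformed, as a map of pairs, into
$U_{s_1}$. Projecting to $X$ finishes the proof, because the projection of
$U_{s_1}$ misses $B$.
\end{proof}

The next step is an averaging argument in the manner of Federer and Fleming. It
uses that a disc of radius $\rho$ in the plane has capacity of order
$1/|\log\rho|$.

\begin{pro}\label{half}
There are $\varepsilon,R>0$, depending only on $n$ and $b$, with the following
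property. If $v(B)\leq\varepsilon\vol X$, then there is a compact set $B'$ with
$v(B')\leq\frac12v(B)$ such that every map $f:L\to X\setminus B'$ with
$f(L_0)\cap B_R=\emptyset$ can be pushed off $B$.
\end{pro}
\begin{proof}
The number $\tau$ will be fixed below. Put
$\varepsilon=\frac12e^{-c_0\tau}$, and let $w$ be as in Proposition
\ref{decay}.

Choose $r=r(n,b)>0$ much smaller than $1$ and than the convexity radius, and
take a maximal $r$-separated set in $X$. Let $\alpha$ run over the ordered
triples of its points with mutual distances at most $3r$, repetitions being
allowed. Let $s_\alpha:\Delta^2\to X$ be the geodesic cone from the first point
over the segment joining the other two. These maps are $c$-Lipschitz, and each
unit ball meets at most $c$ of their images.

By bounded geometry there are vector fields $Z_1,\dots,Z_k$, with $k\leq c$,
which are bounded in $C^1$ and span each tangent space uniformly. For $p$ in a
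small fixed ball of $\RR^k$ put $\Phi_p(x)=\exp_x\sum p_iZ_i(x)$. These maps
are $c$-Lipschitz and move points by less than $1$. For each $x$, the map
$p\mapsto\Phi_p(x)$ sends normalized Lebesgue measure to a measure at most
$c\,d{\vol}$. Put $u_\alpha=w\circ\Phi_p\circ s_\alpha$. Averaging over $p$, we
find a value of $p$ for which
\begin{equation}\label{sum}
\sum_\alpha\int_{\Delta^2}\bigl(u_\alpha^2+|\nabla u_\alpha|^2\bigr)
\leq ce^{-\tau/90}v(B).
\end{equation}

Call $\alpha$ \emph{bad} if $u_\alpha(z)\geq\frac12$ for some $z$. By the
gradient bound, we then have $u_\alpha\geq\frac14$ within distance
$\rho=e^{-c\tau}$ of $z$. The triangle $\Delta^2$ contains a sector with vertex
$z$ of fixed angle and fixed radius $r_0$, and we may assume $\rho<r_0/2$. On
each ray of this sector, for $r_0/2\leq s\leq r_0$,
\[
\tfrac14\leq u_\alpha(s)+\Bigl(\log\frac{r_0}\rho\Bigr)^{1/2}
\Bigl(\int_\rho^{r_0}|\nabla u_\alpha|^2\,s'\,ds'\Bigr)^{1/2}.
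\]
Squaring and integrating, we see that a bad $\alpha$ contributes at least
$1/(c\tau)$ to \eqref{sum}. Let $B'$ be the union of the closed unit balls
about the first vertices of the bad triples. Then
\[
v(B')\leq c\tau e^{-\tau/90}v(B).
\]
Fix $\tau=\tau(n,b)$ so that this is at most $\frac12v(B)$, and fix $R=R(n,b)$
so that $B_R$ contains the $2$-neighborhood of $\Sigma$.

Let $f$ be as in the statement. Subdivide $L$ until the image of each simplex
has diameter less than $r$, order the vertices, and move the image of each
vertex to a nearest point of the separated set. Filling in by geodesic segments
and by the maps $s_\alpha$ gives a map $f'$, which is joined to $f$ by short
geodesics. Since $f$ misses $B'$, the image of $f'$ lies in triangles which are
not bad. So $\Phi_p\circ f'$ takes values in $\{w<\frac12\}$. It is homotopic
to $f$ by a homotopy which moves points by less than $2$, and which therefore
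keeps $L_0$ outside $\Sigma$. Lemma \ref{morse} now applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $B^0=B$ and $B^{j+1}=(B^j)'$. Then $v(B^j)\leq2^{-j}v(B)$. Every nonempty
set has $v\geq1/c$, so $B^k=\emptyset$ for some $k$. Put
$C=\bigcup_{j<k}(B^j)_R$. Then $\vol C\leq ce^{cR}v(B)$.

A map $(L,L_0)\to(X,X\setminus C)$ misses $B^k$. By Proposition \ref{half} it
can be pushed off $B^{k-1}$, then off $B^{k-2}$, and so on down to $B^0$. Each
homotopy is relative to $L_0$.
\end{proof}

\section{Topology of quaternionic K\"ahler manifolds}\label{top}
\begin{proof}[Proof of Theorem B]
Let $M\times(0,\infty)\subset X$ be an open collar at infinity and let $B$ be
its complement. The set $C$ of Theorem A misses $M\times\{s\}$ for large $s$.
Hence every map $(D^j,\partial D^j)\to(X,M\times\{s\})$ with $j\leq2$ can be
deformed, relative to the boundary, into the collar. The collar deformation
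retracts onto $M\times\{s\}$, so $(\bar X,M)$ is $2$-connected.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $\pi_1(X)$ is infinite. The universal covering $\tilde X$ is
noncompact and has bounded geometry. Given a compact set $B\subset\tilde X$,
take $C$ from Theorem A.

Any two points outside $C$ are joined by a path, which can be pushed off $B$.
So $\tilde X$ has one end. Any loop outside $C$ bounds a disc in $\tilde X$,
which can be pushed off $B$. So $\tilde X$ is simply connected at infinity.

Finally, by Stallings' theorem \cite{St}, a contractible open smooth manifold
of dimension at least $5$ which is simply connected at infinity is
diffeomorphic to Euclidean space.
\end{proof}

Let $M$ be a closed quaternionic $CR$ manifold of type $(3,4n)$ whose
characteristic vector fields generate a free action of ${\rm Sp}(1)$ or
${\rm SO}(3)$. By \cite[\S4]{AK}, the quotient, with the sign of its metric
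reversed, is a manifold $X$ of the kind considered here. The map
$\pi_1(M)\to\pi_1(X)$ is surjective with finite kernel. So the first assertion
of Theorem C holds for $\pi_1(M)$ as well.

\begin{corollary}
Let $\mathcal A$ be any local system of abelian groups on $X$, and let
$i\geq4n-2$.
\begin{itemize}
\item[(1)] If $X$ is noncompact, then $H_i(X;\mathcal A)=0$.
\item[(2)] If $X$ is closed, then the support $B$ of any cycle representing a
nonzero class of $H_i(X;\mathcal A)$ satisfies $v(B)>\varepsilon\vol X$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $B$ be the support of an $i$-cycle and suppose
$v(B)\leq\varepsilon\vol X$. Triangulate $X$. By Theorem A, a compactly
supported homotopy moves the $2$-skeleton $X^{(2)}$ off $B$. So the Poincar\'e
dual of the cycle restricts to zero in $H_c^{4n-i}(X^{(2)};\mathcal A)$. This
restriction is injective in degrees at most $2$, so the cycle bounds.
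\end{proof}

\begin{remark}\label{sharp}
{\bf (a)} The quotient of $\HH^n_{\HH}$ by a torsion free cocompact lattice of
${\rm Sp}(n-1,1)$ has bounded geometry. It is an $\RR^4$-bundle over a closed
manifold, and a large disc in a fiber cannot be pushed off the zero section.
Thus Theorems A and B fail in degree $4$.

{\bf (b)} Take a closed connected subgroup of codimension one in the
quaternionic Heisenberg group which admits a lattice. The quotient of
$\HH^n_{\HH}$ by this lattice is diffeomorphic to the product of a closed
nilmanifold with $\RR^2$. It has bounded curvature and infinite volume, but the
conclusion of Theorem A fails. So the bound on the injectivity radius cannot be
dropped.
\end{remark}

\end{document}
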